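\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{summary}{Summary of the results}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{vague}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\iii}{\mathtt{i}}
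\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\uuu}{\mathtt{u}}
\newcommand{\www}{\mathtt{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\amin}{\underline{\alpha}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dima}{dim_A}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\dimaff}{dim_{aff}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Slices and Assouad dimension of planar self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the largest dimension of a slice of a planar self-affine set $X$ satisfying the strong separation condition, without assuming domination or irreducibility. The value is $\max\{0,\dimaff(X)-1\}$ unless exponentially many compositions of the defining maps send one line super-exponentially close to another. We deduce that, outside a set of parameters of codimension at least one, every line meets $X$ in dimension at most $\max\{0,\dimh(X)-1\}$, and $\dima(X)\le\max\{1,\dimh(X)\}$. This answers a question of B\'ar\'any, K\"aenm\"aki, and Yu affirmatively. We also prove the bounds for explicit classes of matrices and all strongly separated translations, which yields a negative answer to another of their questions.
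\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Let $\fii_i(x)=A_ix+v_i$, $i\in\{1,\ldots,N\}$, be invertible affine contractions of the plane, and let $X=\bigcup_i\fii_i(X)$ be their self-affine set. We assume the strong separation condition, that is, the union is disjoint. For strongly irreducible matrices, B\'ar\'any, Hochman, and Rapaport \cite{BHR} identified the Hausdorff dimension $\dimh(X)$ with the affinity dimension $\dimaff(X)$. Their theorem now has a new proof \cite{CSWZ} and a version in all dimensions \cite{LPZ}, and the dimension of every projection of $X$ is known \cite{BKK}.

Much less is known about slices, and therefore about the Assouad dimension $\dima(X)$. Extending \cite{BKR}, B\'ar\'any, K\"aenm\"aki, and Yu \cite{BKY} proved for dominated irreducible systems with $\dimh(X)\ge1$ that
\begin{equation}\label{eq:BKY}
  \dima(X)=1+\max_{x\in X,\;V\in X_F}\dimh(X\cap(V+x))<2,
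\end{equation}
where $X_F$ is the set of Furstenberg directions. When $\dimh(X)<1$, they showed that $X$ is Ahlfors regular or $\dima(X)\ge1$. Anttila and Rutar \cite{AR} generalized the slice formula to weakly dominated systems of any dimension. These results leave the size of the largest slice undetermined. It can exceed the bound that Marstrand's theorem gives for almost every slice \cite[Example 3.4]{BKY}, and the following problem was posed in \cite[Question 1.6]{BKY}.

\begin{vague}
Does a typical self-affine set meet every line in dimension at most $\max\{0,\dimh(X)-1\}$? Are its Assouad and Hausdorff dimensions equal when $\dimh(X)\ge1$?
\end{vague}

This is the self-affine counterpart of Furstenberg's slicing conjecture \cite{Fur}, which was proved by Shmerkin \cite{Shm} and Wu \cite{Wu19}. Bounds for all slices are available for homogeneous self-similar sets with an irrational rotation \cite{Shm,Wu19}, in non-homogeneous self-similar settings by Shmerkin and Usuki \cite{SU}, and for carpets \cite{Alg,AW,FJ}. In these settings the matrices are conformal or diagonal. We know of no earlier sharp bound for all slices of irreducible non-conformal sets of dimension greater than one.

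\subsection{Main contributions}

We introduce an exponent $\kappa\ge0$ which measures how many compositions $\fii_{i_1}\circ\cdots\circ\fii_{i_n}$ can send one line super-exponentially close to another; see \eqref{eq:kappa}.

\begin{summary}
For planar self-affine sets $X$ satisfying the strong separation condition,
\begin{enumerate}
\item the largest dimension of a slice is $\max\{\dimaff(X)-1,\kappa\}$, and $\dima(X)\le\max\{\dimaff(X),1+\kappa\}$,
\item if the maps have algebraic coefficients, then $\kappa$ is determined by exact coincidences of lines,
\item for explicit classes of matrices, $\kappa=0$ whatever the translations are,
\item in a non-degenerate analytic family, the slice dimension exceeds $\max\{0,\dimaff(X)-1\}$ only on a set of parameters of codimension at least one.
\end{enumerate}
\end{summary}

Systems of $N\ge2$ maps satisfying the strong separation condition form an open subset of $\R^{6N}$. The first corollary answers the above question for both the metric and the topological meaning of ``typical''.

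\begin{corollary}\label{cor:typical}
There is a meagre set $E\subset\R^{6N}$ with $\dimh(E)\le6N-1$ such that every planar self-affine set $X$ satisfying the strong separation condition, with parameters outside $E$, has
\[
  \max_{x\in X,\;V\in\RP}\dimh(X\cap(V+x))=\max\{0,\dimh(X)-1\}
\]
and $\dima(X)\le\max\{1,\dimh(X)\}$. In particular, $\dima(X)=\dimh(X)$ if $\dimh(X)\ge1$.
\end{corollary}

The second corollary has no exceptional parameters. Its first condition holds on a non-empty open set of matrix tuples.

\begin{corollary}\label{cor:explicit}
Let $X$ be a planar self-affine set satisfying the strong separation condition. Assume one of the following:
\begin{enumerate}
\item the matrices $A_i$ have non-negative entries, the open cones spanned by their columns are pairwise disjoint, and so are the open cones spanned by their rows,
\item each $A_i$ is a scalar multiple of a matrix with algebraic entries, and the images of $A_1,\ldots,A_N$ freely generate a free subgroup of $\mathrm{PGL}_2(\R)$.
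\end{enumerate}
Then the largest dimension of a slice is $\max\{0,\dimaff(X)-1\}$, and $\dima(X)\le\max\{1,\dimaff(X)\}$.
\end{corollary}

In \cite[Question 1.7]{BKY} it was asked whether a dominated set as in that paper, of dimension at most one and with zero Hausdorff measure, must have $\dima(X)>1$. The answer is negative. Moreover, the characterization of Ahlfors regularity by equality of the lower dimension $\diml$ and the Assouad dimension, proved in \cite[Theorem 3.5]{BKY} for $\dimh(X)<1$, fails at the endpoint.

\begin{corollary}\label{cor:small}
Let $X$ be a dominated irreducible set covered by Corollary \ref{cor:typical} or \ref{cor:explicit}, with $s=\dimh(X)<1$. Then either $X$ is Ahlfors regular, or $\HH^s(X)=0$ and $\dima(X)=1$. The second alternative occurs. There is also a dominated irreducible set satisfying the strong separation condition for which $\diml(X)=\dimh(X)=\dima(X)=1$ and $\HH^1(X)=0$.
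\end{corollary}

The proof starts as in Furstenberg's approach \cite{Fur} (see also \cite{Wu19,Aus}): a largest slice gives an ergodic measure on pairs consisting of a line and a point on it. This measure need not have any independence properties, so the dimension theorems for self-affine measures do not apply to it. We use entropy estimates of Ledrappier--Young type \cite{LY,Feng} to obtain approximate independence, and then apply Hochman's inverse theorem \cite{Hoc} twice. The first application compares two points on the same line and shows that, if the slice is too large, the direction of the line has dimension zero. The second shows that the lines concentrate.

The first step owes much to the use of product structure in thin tubes by Orponen \cite{Orp} and Wu \cite{Wu25}. Li, Pan, and Zhang \cite{LPZ} also obtain entropy growth from fibre measures, for Bernoulli measures with simple Lyapunov spectrum. The step is also reminiscent of the high entropy method of Einsiedler and Katok \cite{EK}. The second step follows the pattern of \cite{Hoc,Shm}. Our argument does not depend on the order of the Lyapunov exponents, which is why it covers all lines and needs no domination.

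\subsection{Open problems}

Let $\kappa_0\le\kappa$ be the exponent defined by exact coincidences of lines. We prove $\kappa=\kappa_0$ for algebraic parameters, but we have not been able to settle the following in general.

\begin{question}
Under the strong separation condition, is the largest dimension of a slice always $\max\{\dimaff(X)-1,\kappa_0\}$?
\end{question}

For diagonal matrices this is closely related to the exact overlaps conjecture for arbitrary ergodic measures. The recent proofs of that conjecture \cite{OAI,KK} concern self-similar measures. We also do not know the optimal size of the exceptional set in Corollary \ref{cor:typical}.

Section \ref{sec:main} contains the theorems and the proofs of the corollaries. Sections \ref{sec:measures}--\ref{sec:concentration} establish the slice formula, Section \ref{sec:explicit} treats explicit systems, and Section \ref{sec:typical} treats analytic families.

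\section{Preliminaries}

\subsection{Self-affine sets}

Throughout, $N\ge2$, $\|A_i\|<1$, and logarithms are in base $2$. We write $\Sigma$, $\Sigma_n$, and $\Sigma_*$ for the infinite words, the words of length $n$, and the finite words over $\{1,\ldots,N\}$. For $\iii=i_1\cdots i_n$, put $\fii_\iii=\fii_{i_1}\circ\cdots\circ\fii_{i_n}$ and $A_\iii=A_{i_1}\cdots A_{i_n}$, and let $[\iii]\subset\Sigma$ be the cylinder. Under the strong separation condition the canonical projection $\pi\colon\Sigma\to X$ is a bijection and
\[
  \delta=\min_{i\ne j}\dist(\fii_i(X),\fii_j(X))>0.
\]
After a homothety with rational ratio, we may assume that each $\fii_i$ maps the closed unit disc $B$ into its interior. Let $\alpha_1(A)\ge\alpha_2(A)$ be the singular values, and define $\amin$ and $c>0$ by
\[
  \amin=\min_i\alpha_2(A_i),\qquad 2^{-c}=\max_i\alpha_1(A_i).
\]
The singular value function $\fii^t(A)$ equals $\alpha_1(A)^t$ for $0\le t\le1$, $\alpha_1(A)^{2-t}|\det A|^{t-1}$ for $1\le t\le2$, and $|\det A|^{t/2}$ for $t\ge2$. The affinity dimension is the zero of the strictly decreasing pressure $P(t)=\lim_n\frac1n\log\sum_{\iii\in\Sigma_n}\fii^t(A_\iii)$. It bounds $\dimh(X)$ from above and depends continuously on the matrices \cite{FS}.

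The Assouad dimension of a set $F$ is the infimum of those $t$ for which $F\cap B(x,R)$ can be covered by $O((R/r)^t)$ balls of radius $r$, uniformly in $x$ and $0<r<R$. A weak tangent of $X$ is a Hausdorff limit of sets $\rho_n^{-1}(X-x_n)\cap B$ with $x_n\in X$ and $\rho_n\to0$. By \cite[Proposition 5.7]{KOR}, some weak tangent has Hausdorff dimension $\dima(X)$.

The system is \emph{irreducible} if the matrices have no common invariant line, and \emph{strongly irreducible} if they preserve no finite union of lines. It is \emph{dominated} if $\alpha_2(A_\iii)/\alpha_1(A_\iii)$ decays exponentially in $|\iii|$, uniformly in $\iii$. Equivalently \cite{BG}, there is a finite union $\CC\subsetneq\RP$ of closed intervals which every $A_i$ maps into its interior. In this case
\[
  X_F=\bigcap_{n\ge1}\bigcup_{\iii\in\Sigma_n}A_\iii^{-1}\,\overline{\RP\setminus\CC}
\]
is compact and $A_i^{-1}X_F\subset X_F$. A dominated irreducible system is strongly irreducible, and its $X_F$ is not a singleton \cite[\S2]{BKY}.

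The next theorem is \cite[Theorem 1.1]{BHR}, or Hutchinson's theorem \cite{Hut} when the matrices are conformal in some basis.

\begin{theorem}\label{thm:BHR}
If $X$ is strongly irreducible and satisfies the strong separation condition, then $\dimh(X)=\min\{2,\dimaff(X)\}$.
\end{theorem}

We also need the following parts of \cite[Theorems 3.2, 3.3, 3.5, and 3.6]{BKY}.

\begin{theorem}\label{thm:BKY}
Let $X$ be dominated and satisfy the strong separation condition. Assume that $X_F$ is not a singleton and write $s=\dimh(X)$.
\begin{enumerate}
\item If $s\ge1$, then \eqref{eq:BKY} holds.
\item If $s\le1$, then $X$ is Ahlfors regular if and only if $\HH^s(X)>0$. If it is regular, then $\proj_{V^\perp}\circ\fii_\iii\ne\proj_{V^\perp}\circ\fii_\jjj$ for all $V\in X_F$ and $\iii\ne\jjj$. If it is not, then $\dima(X)\ge1$.
\item If $X$ is irreducible, then $\diml(X)=\min\{1,s\}$.
\end{enumerate}
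\end{theorem}

\subsection{Lines}

We identify $\ell=(e,y)\in S^1\times\R\subset\R^3$ with the oriented line $\{z:\la e,z\ra=y\}$. The lines meeting $B$ form the compact set $\LL=S^1\times[-1,1]$. Put
\[
  r_\iii(e)=|A_\iii^\top e|,\qquad\lambda_\iii(e)=|\det A_\iii|/r_\iii(e).
\]
Then
\begin{equation}\label{eq:action}
  \fii_\iii^{-1}\ell=r_\iii(e)^{-1}\bigl(A_\iii^\top e,\;y-\la e,\fii_\iii(0)\ra\bigr),
\end{equation}
and $\fii_\iii$ maps $\fii_\iii^{-1}\ell$ onto $\ell$ as a similarity of ratio $\lambda_\iii(e)$. Both $r$ and $\lambda$ are multiplicative cocycles, with values in $[\amin,2^{-c}]$ on single letters. Observe that $\fii_\iii^{-1}\ell\in\LL$ if and only if $\ell$ meets $\fii_\iii(B)$.

\subsection{Entropy}

For a random vector $U$ and $k\ge0$, let $[U]_k$ be the dyadic cube of side $2^{-\lfloor k\rfloor}$ containing $U$. For a discrete random variable $Z$, we write $\PP(Z\mid\CC)$ for the conditional probability of the value which $Z$ actually takes. Thus $H(Z\mid\CC)=-\EE\log\PP(Z\mid\CC)$, and $I(Z;\BB\mid\CC)=H(Z\mid\CC)-H(Z\mid\BB\vee\CC)$. We use three elementary facts.
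\begin{itemize}
\item[(E1)] If $Z_n$ takes $2^{O(n)}$ values and, with probability tending to one, lies in a $\CC_n$-measurable list of $2^{o(n)}$ values, then $H(Z_n\mid\CC_n)=o(n)$.
\item[(E2)] If $\CC\subset\BB$, then $\EE[\PP(Z\mid\CC)/\PP(Z\mid\BB)]\le1$.
\item[(E3)] If $Z$ takes values in a finite set $S$ and $w>0$, then $H(Z)+\EE\log w(Z)\le\log\sum_Sw$.
\end{itemize}

For a measure $\mu$ on $\R$, let $H_L(\mu)$ be its entropy, not normalized, for the dyadic partition of level $L$. A level $j$ \emph{component} of $\mu$ is its normalized restriction to a level $j$ dyadic interval, rescaled to $[0,1)$. Components are sampled according to $\mu$. We call a probability measure on $[0,1)$ \emph{$(\eps,l,L)$-sparse} if a component with level uniform in $\{0,\ldots,L-1\}$ has $H_l>(1-\eps)l$ with probability at most $\eps$.

\begin{lemma}\label{lem:growth}
For $0<\eps<\frac12$ and $l\ge1$ there is $0<\tau<1$ such that the following holds for all large $L$. If $\mu,\nu$ are probability measures on $[0,1)$, $\mu$ is $(\eps,l,L)$-sparse, and $H_L(\nu)>6\eps L$, then $H_L(\mu*\nu)\ge H_L(\mu)+\tau L$.
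\end{lemma}

\begin{proof}
Hochman's inverse theorem \cite[Theorem 2.7]{Hoc} provides $\tau$ with the following property for large $L$. If $H_L(\mu*\nu)<H_L(\mu)+\tau L$, there are disjoint $I,J\subset\{1,\ldots,L\}$ with $\#(I\cup J)>(1-\eps)L$ such that, with probability greater than $1-\eps$, a component of $\mu$ of any given level in $I$ has $H_l>(1-\eps)l$, and a component of $\nu$ of any given level in $J$ has $H_l<\eps l$. Sparseness gives $\#I\le2\eps L+1$. Up to an error $O(l)$, the entropy $H_L(\nu)$ is the sum over the levels of the mean of $H_l/l$ on components. Hence $H_L(\nu)\le5\eps L+O(l)\le6\eps L$.
\end{proof}

\section{Main results}\label{sec:main}

Let $\VV\subset\RP$ be a closed set with at least two points such that $A_i^{-1}\VV\subset\VV$ for all $i$. Let $\LL(\VV)$ consist of the lines in $\LL$ with direction in $\VV$. For $t\ge0$ and $0\le\rho\le\infty$, define
\[
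  Z_n(t,\rho)=\sup_{\ell=(e,y),\,\ell'\in\LL(\VV)}\;\sum\bigl\{\lambda_\iii(e)^t:\iii\in\Sigma_n,\ \fii_\iii^{-1}\ell\in\LL,\ |\fii_\iii^{-1}\ell-\ell'|\le\rho\bigr\}
\]
and
\begin{equation}\label{eq:kappa}
\begin{split}
  \kappa(\VV)&=\sup\{t\ge0:\text{for each }C>0,\ Z_n(t,2^{-Cn})\ge1\text{ for all large }n\},\\
  \kappa_0(\VV)&=\sup\{t\ge0:Z_n(t,0)\ge1\text{ for all large }n\}.
\end{split}
\end{equation}
The value $t=0$ always qualifies. We omit $\VV$ when $\VV=\RP$. The first theorem is proved in Section \ref{sec:concentration}.

\begin{theorem}\label{thm:main}
If $X$ is a planar self-affine set satisfying the strong separation condition, then
\[
  \max_{x\in X,\;V\in\VV}\dimh(X\cap(V+x))=\max_{x\in X,\;V\in\VV}\dima(X\cap(V+x))=\max\{\dimaff(X)-1,\kappa(\VV)\}
\]
and $\dima(X)\le\max\{\dimaff(X),1+\kappa\}$. If in addition $X$ is dominated, $X_F$ is not a singleton, and $\dimh(X)\ge1$, then $\dima(X)=\max\{\dimaff(X),1+\kappa(X_F)\}$.
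\end{theorem}

The next theorem, proved in Section \ref{sec:explicit}, makes $\kappa$ accessible for specific systems.

\begin{theorem}\label{thm:explicit}
If all entries of $A_i$ and $v_i$ are algebraic, then $\kappa=\kappa_0$. If the matrices satisfy condition (1) or (2) of Corollary \ref{cor:explicit}, then $\kappa=0$ for all translations.
\end{theorem}

\begin{example}\label{ex:main}
For $0<a\le\frac17$, let $\fii_i(x)=aM_i(x+(1,1))$, where
\[
  M_1=\begin{pmatrix}1&1\\2&1\end{pmatrix},\qquad
  M_2=\begin{pmatrix}1&1\\2&3\end{pmatrix},\qquad
  M_3=\begin{pmatrix}2&0\\6&1\end{pmatrix}.
\]
These maps are contractions. In terms of slopes, the column cones are $(1,2)$, $(2,3)$, $(3,\infty)$, and the row cones are $(\frac12,1)$, $(1,\frac32)$, $(0,\frac16)$. Hence $\kappa=0$. Each $\fii_i$ sends the closed first quadrant into its own open column cone, so the strong separation condition holds.

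The interval of slopes $[\frac12,7]$ is mapped into its interior, so the system is dominated. It is irreducible, since the eigendirections of $M_3$ have slopes $6$ and $\infty$, and $M_1$ preserves neither. The vertical direction is fixed by $M_3$ and so belongs to $X_F$. The maps $\fii_1$ and $\fii_2$ have the same first coordinate. By Theorem \ref{thm:BKY}(2), if $s=\dimh(X)\le1$, then $\HH^s(X)=0$ and $\dima(X)\ge1$.

The sum $M_1+M_2+M_3$ has eigenvalues $9$ and $0$. As all entries are non-negative, $P(1)=\log(9a)$. Theorems \ref{thm:BHR}, \ref{thm:BKY}, and \ref{thm:main} now give
\begin{align*}
  a<\tfrac19&:\quad s<1=\dima(X)\ \text{ and }\ \HH^s(X)=0,\\
  a=\tfrac19&:\quad\diml(X)=s=\dima(X)=1\ \text{ and }\ \HH^1(X)=0,\\
  a>\tfrac19&:\quad1<s=\dima(X).
\end{align*}
\end{example}

An \emph{analytic family} is a real-analytic map $\theta\mapsto(A_i(\theta),v_i(\theta))_{i=1}^N$ on a connected open set $\Theta\subset\R^d$, with $\|A_i(\theta)\|<1$. A parameter is \emph{admissible} if the matrices are invertible and the attractor $X_\theta$ satisfies the strong separation condition. This is an open condition. The family is \emph{non-degenerate} if every uncountable subset of $\Sigma$ contains three words whose images under $\pi_\theta$ fail to be collinear for some $\theta\in\Theta$. The last theorem is proved in Section \ref{sec:typical}.

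\begin{theorem}\label{thm:typical}
In a non-degenerate analytic family, the admissible parameters for which some slice of $X_\theta$ has dimension greater than $\max\{0,\dimaff(X_\theta)-1\}$ form a meagre set of Hausdorff dimension at most $d-1$. The following families are non-degenerate:
\begin{enumerate}
\item the family of all $N$-tuples of affine contractions, where $d=6N$,
\item the family of all translations of a fixed dominated tuple with $\max_i\|A_i\|<\frac12$, where $d=2N$.
\end{enumerate}
\end{theorem}

We now deduce the corollaries.

\begin{proof}[Proof of Corollary \ref{cor:typical}]
If the system is not strongly irreducible, then $A_1^k$ and $A_2^k$ share an eigenvector for some $k\ge1$, and so $\det(A_1^kA_2^k-A_2^kA_1^k)=0$. For each $k$ this is a non-trivial polynomial equation. Let $E$ be the union of these hypersurfaces and the exceptional set of Theorem \ref{thm:typical}(1). Outside $E$, Theorem \ref{thm:main} gives $\dimaff(X)\le2$ and $\kappa\le\max\{0,\dimaff(X)-1\}$, while Theorem \ref{thm:BHR} gives $\dimh(X)=\dimaff(X)$. The claims follow from Theorem \ref{thm:main}.
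\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Combine Theorems \ref{thm:main} and \ref{thm:explicit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
By Theorem \ref{thm:BHR} and the previous corollaries, $\dima(X)\le1$. The dichotomy therefore follows from Theorem \ref{thm:BKY}(2). Example \ref{ex:main} supplies the required sets.
\end{proof}

\section{Slices and invariant measures}\label{sec:measures}

In this section we show that the largest slice is realized by an ergodic measure. Consider the homeomorphism
\[
  T(\omega,e)=\bigl(\sigma\omega,\,A_{\omega_1}^\top e/|A_{\omega_1}^\top e|\bigr)
\]
of $\Omega=\{1,\ldots,N\}^{\mathbb Z}\times S^1$, where $\sigma$ is the left shift. Let $\PP$ be a $T$-invariant probability measure. Let $e_n$ be the second coordinate of $T^n(\omega,e)$, and define
\begin{gather*}
  W_n=\omega_1\cdots\omega_n,\quad x_n=\pi(\omega_{n+1}\omega_{n+2}\cdots),\quad y_n=\la e_n,x_n\ra,\quad\ell_n=(e_n,y_n),\\
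  r_n=r_{W_n}(e_0),\quad\lambda_n=\lambda_{W_n}(e_0),\quad a_n=\la e_0,\fii_{W_n}(0)\ra.
\end{gather*}
Then $x_n\in X\cap\ell_n$, $\ell_n=\fii_{W_n}^{-1}\ell_0$, and
\begin{equation}\label{eq:basic}
  y_0=a_n+r_ny_n.
\end{equation}
Let $\FF_n$ be generated by $e_n$ and $(\omega_k)_{k\le n}$, and let $\GG_n$ be generated by $\FF_n$ and $y_n$. For $n\ge0$ we have $\FF_n=\FF_0\vee W_n$ and $\GG_n=\GG_0\vee W_n$. Put
\[
  h_1=H(\omega_1\mid\FF_0),\quad h_0=H(\omega_1\mid\GG_0),\quad\chi=-\EE\log r_1,\quad\chi'=-\EE\log\lambda_1,\quad\beta=\frac{h_1-h_0}{\chi}.
\]
By the chain rule, $H(W_n\mid\FF_0)=nh_1$ and $H(W_n\mid\GG_0)=nh_0$. If $\PP$ is ergodic, Birkhoff's theorem gives almost surely
\begin{equation}\label{eq:birkhoff}
\begin{aligned}
  \PP(W_n\mid\FF_0)&=2^{-h_1n+o(n)},& r_n&=2^{-\chi n+o(n)},\\
  \PP(W_n\mid\GG_0)&=2^{-h_0n+o(n)},& \lambda_n&=2^{-\chi'n+o(n)}.
\end{aligned}
\end{equation}

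Write $Z_n(t)=Z_n(t,\infty)$. This sequence is submultiplicative, so $\lim_n\frac1n\log Z_n(t)=\inf_n\frac1n\log Z_n(t)$. The limit is continuous and strictly decreasing in $t$, non-negative at $t=0$, and negative for large $t$. Let $\Delta=\Delta(\VV)$ be its zero. Clearly $\kappa(\VV)\le\Delta$.

\begin{proposition}\label{prop:variational}
Assume the strong separation condition.
\begin{enumerate}
\item Every line $\ell$ with direction in $\VV$ has $\dima(X\cap\ell)\le\Delta$.
\item There is an ergodic $\PP$ with $h_0=\Delta\chi'$ such that, almost surely, $\ell_0\in\LL(\VV)$ and $\dimh(X\cap\ell_0)=\Delta$.
\item We have $\Delta\ge\dimaff(X)-1$. If the inequality is strict, then the measure in (2) has $\beta<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $t>\Delta$, $0<\rho<1$, and $\ell=(e,y)\in\LL(\VV)$. Consider the minimal words $\iii$ with $\lambda_\iii(e)\le\rho$ for which $\fii_\iii(B)$ meets $\ell$. They have $\lambda_\iii(e)>\amin\rho$, so there are at most $(\amin\rho)^{-t}\sum_nZ_n(t)$ of them. Thus $X\cap\ell$ is covered by $O(\rho^{-t})$ intervals of length $2\rho$, uniformly in $\ell$.

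If $F=X\cap\ell\cap B(x,R)$ has at least two points, let $\iii$ be the longest word with $F\subset\fii_\iii(X)$. Then $\delta\lambda_\iii(e)\le2R$, and $F$ lies in a similar copy of $X\cap\fii_\iii^{-1}\ell$ with ratio $\lambda_\iii(e)$. Hence $O((R/r)^t)$ intervals of length $r$ cover $F$.

(2) Since $Z_n(\Delta)\ge1$, there is a line $\ell=(e,y)\in\LL(\VV)$ for which the defining sum is at least $\frac12$. Choose a word $\iii=i_1\cdots i_n$ of this sum at random, with probability proportional to $\lambda_\iii(e)^\Delta$. Then $H(\iii)+\Delta\EE\log\lambda_\iii(e)\ge-1$. Let $Q_n$ be the average, over $0\le k<n$, of the laws of the pairs $(\fii_{i_1\cdots i_k}^{-1}\ell,\,i_{k+1})$.

For a probability measure $Q$ on $\LL\times\{1,\ldots,N\}$, the conditional entropy $H_Q$ of the letter given the line is the infimum of $-\int\log p_i(\ell)\,dQ$ over continuous positive probability vectors $(p_i(\ell))_i$. So $H_Q$ is concave and upper semicontinuous in $Q$. The chain rule gives $H_{Q_n}+\Delta\int\log\lambda_i(e)\,dQ_n\ge-1/n$. A weak$^*$ accumulation point $Q$ therefore satisfies
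\[
  H_Q+\Delta\int\log\lambda_i(e)\,dQ\ge0,
\]
and under $Q$ the lines $\ell$ and $\fii_i^{-1}\ell$ have the same law, supported on $\LL(\VV)$.

Thus $Q$ defines a two-sided stationary Markov chain, in which the letter $\omega_{n+1}$ is drawn from $Q$ conditioned on the current line, and the next line is its preimage under $\fii_{\omega_{n+1}}$. The line at time $0$ meets $\fii_{W_n}(B)$ for all $n$, so it contains $x_0$ and coincides with $\ell_0$ as defined above. We obtain a $T$-invariant measure with $h_0=H_Q\ge\Delta\chi'$. Backward Birkhoff averages show that invariant sets are $\FF_0$-measurable up to null sets. Consequently $h_0-\Delta\chi'$ is the average of its values on the ergodic components, and some component $\PP$ has $h_0\ge\Delta\chi'$ and $\ell_0\in\LL(\VV)$ almost surely.

The conditional law of $x_0$ given $\GG_0$ is supported on $X\cap\ell_0$. Points of $X\cap\ell_0$ outside $\fii_{W_n}(X)$ are at distance at least $\delta\lambda_n$ from $x_0$. The open ball of this radius about $x_0$ thus has conditional measure at most $\PP(W_n\mid\GG_0)$. By \eqref{eq:birkhoff}, $\dimh(X\cap\ell_0)\ge h_0/\chi'\ge\Delta$. By (1) equality holds. In particular, $\Delta\le1$.

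(3) The line $(e,y)$ meets $\fii_\iii(B)$ for $y$ in an interval of length $2r_\iii(e)$. Integrating over $y\in[-1,1]$, we get
\[
  \sum_{\iii\in\Sigma_n}r_\iii(e)^{1-\Delta}|\det A_\iii|^\Delta=\sum_{\iii\in\Sigma_n}r_\iii(e)\lambda_\iii(e)^\Delta\le Z_n(\Delta)
\]
whenever $e^\perp\in\VV$. Fix two non-parallel such vectors $e$. For each $\iii$, one of them has $r_\iii(e)$ comparable to $\alpha_1(A_\iii)$. Therefore $P(1+\Delta)\le0$.

Suppose that $P(1+\Delta)<0$. Since $H(W_n)\ge nh_1$ and $\fii^{1+\Delta}(A_{W_n})\ge r_n\lambda_n^\Delta$, fact (E3) gives $h_1-\chi-\Delta\chi'\le P(1+\Delta)<0$. As $h_0=\Delta\chi'$, this says that $\beta<1$.
\end{proof}

\section{Entropy of projections}\label{sec:entropy}

Throughout this section $\PP$ is ergodic. We first show that $y_0$ has entropy dimension $\beta$ given $\FF_0$, and that almost all of its components have this dimension too. We then prove a rigidity statement for random affine images of $y_0$. We write ``w.h.p.'' for ``with probability tending to one as $n\to\infty$''; in such statements $o(n)$ denotes a suitable deterministic sequence.

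By \eqref{eq:birkhoff}, w.h.p.\ $r_k=2^{-\chi k+o(n)}$ for all $k\le n$. Moving $e_0$ within $[e_0]_{\chi n}$ changes $A_{W_k}^\top e_0$ by $O(2^{-\chi n-ck})$. Since $c\le\chi$, formula \eqref{eq:action} shows that w.h.p., for all $k\le n$,
\begin{equation}\label{eq:precision}
\begin{split}
  &[e_0]_{\chi n}\text{ and }W_k\text{ determine }e_k\text{ and }\log r_k\text{ up to an error }2^{-cn+o(n)},\\
  &[\ell_0]_{\chi n}\text{ and }W_k\text{ determine }y_k\text{ up to an error }2^{-\chi(n-k)+o(n)}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:LY}
We have
\begin{gather}
  H(W_n\mid[\ell_0]_{\chi n})=nh_0+o(n),\label{eq:tube}\\
  H([y_0]_m\mid[e_0]_m)=\beta m+o(m),\qquad H([y_0]_m\mid\FF_0)=\beta m+o(m).\label{eq:beta}
\end{gather}
Moreover, for each $b<\beta$, the probability that $\PP([y_0]_m\mid\FF_0)>2^{-bm}$ tends to zero as $m\to\infty$.
\end{lemma}

\begin{proof}
The lower bound in \eqref{eq:tube} holds because $[\ell_0]_{\chi n}$ is $\GG_0$-measurable. Fix $\eps>0$. By martingale convergence, there are $q$ and a finite partition $\mathcal P$ of $\R^3$, with boundaries null for the law of $\ell_0$, such that
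\[
  H(\omega_1\mid\mathcal P(\ell_0),\omega_{-q+1},\ldots,\omega_0)<h_0+\eps.
\]
By \eqref{eq:precision} and stationarity, $[\ell_0]_{\chi n}$ and $W_k$ predict $\mathcal P(\ell_k)$ correctly w.h.p., uniformly in $q\le k\le(1-\eps)n$. For these $k$ and large $n$, we thus have $H(\omega_{k+1}\mid[\ell_0]_{\chi n},W_k)<h_0+2\eps$. Summing over $k$ and letting $\eps\downarrow0$ proves \eqref{eq:tube}. The same argument, with $e_0$ in place of $\ell_0$, gives $H(W_n\mid[e_0]_{\chi n})=nh_1+o(n)$.

Since $|y_0-a_n|\le r_n$, fact (E1) gives $H([y_0]_{\chi n}\mid W_n,[e_0]_{\chi n})=o(n)$. By the chain rule,
\[
  H([y_0]_{\chi n}\mid[e_0]_{\chi n})=H(W_n\mid[e_0]_{\chi n})-H(W_n\mid[\ell_0]_{\chi n})+o(n)=\beta\chi n+o(n).
\]
A bounded change of level changes entropies by $O(1)$, so the first half of \eqref{eq:beta} follows.

Let $n=\lfloor m/\chi\rfloor$ and $J=-\log\PP(W_n\mid\FF_0,[y_0]_m)\ge0$. By \eqref{eq:tube}, $\EE J\le nh_0+o(n)$. By (E2) and \eqref{eq:birkhoff}, $J\ge nh_0-o(n)$ w.h.p. Hence $J/n\to h_0$ in probability. The inequality $\PP([y_0]_m\mid\FF_0)\,2^{-J}\le\PP(W_n\mid\FF_0)$ and \eqref{eq:birkhoff} now prove the last assertion. It implies $H([y_0]_m\mid\FF_0)\ge\beta m-o(m)$, which completes \eqref{eq:beta}.
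\end{proof}

Let $\mu_j$ be the conditional law of the fractional part of $2^jy_0$ given $\FF_0$ and $[y_0]_j$.

\begin{lemma}\label{lem:uniform}
If $0<\eps<1-\beta$, then there is $l$ such that, for all large $m$,
\[
  \frac1m\sum_{j=0}^{m-1}\PP\bigl(H_l(\mu_j)>(1-\eps)l\bigr)\le\eps^2.
\]
\end{lemma}

\begin{proof}
Let $J_{j,l}=-\log\PP([y_0]_{j+l}\mid\FF_0,[y_0]_j)$. We claim that for $0\le b<\beta$,
\begin{equation}\label{eq:uniform}
  \sup_{j\ge0}\PP(J_{j,l}\le bl)\to0\quad\text{as }l\to\infty.
\end{equation}
The event in question is $\{y_0\in E\}$, where $E$ is an $\FF_0$-measurable union of level $j+l$ intervals, at most $2^{bl}$ of which lie in any level $j$ interval. The events $\Omega_n=\{\amin2^{-j}\le r_n\le2^{-j}\}\in\FF_n$, $n\ge0$, cover $\Omega$. Put $E_n=\{u\in[-1,1]:a_n+r_nu\in E\}$ on $\Omega_n$, and $E_n=\emptyset$ elsewhere. This set is $\FF_n$-measurable and meets $O(2^{bl})$ intervals of level $l$.

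The numbers $r_n\circ T^{-n}$ decrease by a factor at least $2^c$ at each step. So, at each point of $\Omega$, at most $M$ of the sets $E_n\circ T^{-n}$ are non-empty, where $M$ depends only on $\amin$ and $c$. Their union $E'$ is $\FF_0$-measurable and meets $O(2^{bl})$ intervals of level $l$. By \eqref{eq:basic} and invariance,
\[
  \PP(y_0\in E)\le\sum_n\PP(y_n\in E_n)=\sum_n\PP(y_0\in E_n\circ T^{-n})\le M\,\PP(y_0\in E').
\]
For $b<b'<\beta$, the last probability is at most $O(2^{(b-b')l})$ plus the probability that $\PP([y_0]_l\mid\FF_0)>2^{-b'l}$. Lemma \ref{lem:LY} yields \eqref{eq:uniform}.

Write $u_j=H_l(\mu_j)/l$, which is a conditional expectation of $J_{j,l}/l$. By Jensen's inequality and \eqref{eq:uniform}, $\eta(l)=\sup_j\EE(\beta-u_j)^+$ tends to zero. The chain rule and \eqref{eq:beta} give $\frac1m\sum_{j<m}\EE u_j\le\beta+o(1)$. Hence $\frac1m\sum_{j<m}\EE(u_j-\beta)^+\le\eta(l)+o(1)$, and Markov's inequality finishes the proof.
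\end{proof}

The next proposition says that a random affine map which is nearly independent of $y_0$, and does not increase its entropy, has a nearly determined value at $y_0$.

\begin{proposition}\label{prop:rigidity}
Suppose that $\beta<1$. Consider a sequence of integers $m\to\infty$ and, for each of them, an extension of $(\Omega,\PP)$ with $\sigma$-algebras $\CC\subset\BB$, where $\FF_0\subset\BB$. Let $a$ and $r$ be $\BB$-measurable real random variables with $\|r-1\|_\infty\to0$, and put $U=a+ry_0$. Assume that
\begin{enumerate}
\item $I([y_0]_m;\BB\mid\FF_0)=o(m)$,
\item $H([y_0]_m\mid\CC)\le\beta m+o(m)$ and $H([U]_m\mid\CC)\le\beta m+o(m)$.
\end{enumerate}
Then $I([y_0]_m;\BB\mid\CC)=o(m)$ and $H([U]_m\mid\CC,[y_0]_m)=o(m)$.
\end{proposition}

\begin{proof}
By (1) and \eqref{eq:beta}, $H([y_0]_m\mid\BB)\ge\beta m-o(m)$. Together with (2), this proves the first assertion.

Fix a small $\eps>0$, take $l$ from Lemma \ref{lem:uniform} and $\tau$ from Lemma \ref{lem:growth}, and fix a large $L$. Changing $m$ by less than $L$, we may assume that $L$ divides $m$. We also assume $\|r-1\|_\infty\le2^{-L}$. Below, $k$ runs through $0,L,\ldots,m-L$. The constants in $O(\cdot)$ are absolute, and $o(m)$ refers to $m\to\infty$ with $L$ fixed. The level $j$ components of $\mu_k$ are distributed as $\mu_{k+j}$, so Lemma \ref{lem:uniform} and Markov's inequality give
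\begin{equation}\label{eq:sparse}
  \sum_k\PP(\mu_k\text{ is not }(\eps,l,L)\text{-sparse})\le\eps m/L.
\end{equation}

Let $Y_k$ be the left endpoint of $[y_0]_k$ and $S_k=a+rY_k$. Then
\begin{equation}\label{eq:linear}
  |U-S_k-(y_0-Y_k)|\le2^{-k-L}.
\end{equation}
Let $\DD_k=\CC\vee[y_0]_k\vee[S_k]_k$, and let $\nu_k$ be the conditional law of the fractional part of $2^kS_k$ given $\DD_k$. Let $\xi_k,\zeta_k\in\{0,\ldots,2^L-1\}$ be the positions of $[y_0]_{k+L}$ in $[y_0]_k$ and of $[S_k]_{k+L}$ in $[S_k]_k$, respectively. Both $\DD_k$ and $\zeta_k$ are measurable with respect to $\BB\vee[y_0]_k$. By the chain rule, assumption (1), and the first assertion,
\[
  \sum_kI(\xi_k;\BB\mid\FF_0,[y_0]_k)=o(m),\qquad\sum_kI(\xi_k;\BB\mid\DD_k)\le\sum_kI(\xi_k;\BB\mid\CC,[y_0]_k)=o(m).
\]
Pinsker's inequality now compares the conditional laws of $\xi_k$ given $\FF_0\vee[y_0]_k$, given $\BB\vee[y_0]_k$, and given $\DD_k$: their expected total variation distances tend to zero on average over $k$. In the same sense, the law of $(\xi_k,\zeta_k)$ given $\DD_k$ approaches the product of the level $L$ discretizations of $\mu_k$ and $\nu_k$. Entropy is uniformly continuous on a fixed finite alphabet, so
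\begin{equation}\label{eq:convolution}
  \sum_kH(\xi_k+\zeta_k\mid\DD_k)\ge\sum_k\bigl(\EE H_L(\mu_k*\nu_k)-O(1)\bigr)-o(m).
\end{equation}

By \eqref{eq:linear}, $[U]_k$ has $O(1)$ possible values given $\DD_k$. Also, given $\DD_k$, each of $[U]_{k+L}$ and $\xi_k+\zeta_k$ determines the other up to $O(1)$ choices. Thus
\[
  H([U]_{k+L}\mid[U]_k,\CC)\ge H(\xi_k+\zeta_k\mid\DD_k)-O(1).
\]
Let $G_k$ be the event that $\mu_k$ is sparse and $H_L(\nu_k)>6\eps L$. Apply Lemma \ref{lem:growth} on $G_k$, and the general bound $H_L(\mu*\nu)\ge H_L(\mu)-O(1)$ elsewhere. Since $\sum_k\EE H_L(\mu_k)=\beta m+o(m)$ by \eqref{eq:beta}, estimate \eqref{eq:convolution} gives
\[
  H([U]_m\mid\CC)\ge H([U]_0\mid\CC)+\beta m+\tau L\sum_k\PP(G_k)-O(m/L)-o(m).
\]
Comparing with (2), we find
\begin{equation}\label{eq:fewgains}
  H([U]_0\mid\CC)+\tau L\sum_k\PP(G_k)\le O(m/L)+o(m).
\end{equation}

Finally, \eqref{eq:linear} also gives
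\[
  H([U]_{k+L}\mid[U]_k,\CC,[y_0]_m)\le H(\zeta_k\mid\DD_k)+O(1)=\EE H_L(\nu_k)+O(1).
\]
Summing and using \eqref{eq:sparse} and \eqref{eq:fewgains}, we obtain
\[
  H([U]_m\mid\CC,[y_0]_m)\le7\eps m+O(m/(\tau L))+o(m).
\]
As $\tau$ does not depend on $L$, we may let $m\to\infty$, then $L\to\infty$, and then $\eps\downarrow0$.
\end{proof}

\section{Concentration of lines}\label{sec:concentration}

In this section we prove Theorem \ref{thm:main}. The strong separation condition is assumed, and $\PP$ is an ergodic measure with $h_0>0$ and $\beta<1$. By stationarity, Proposition \ref{prop:rigidity} may be applied with $(y_n,\FF_n)$ in place of $(y_0,\FF_0)$.

We begin with the direction. Two points on the same line give two copies of the projected measure, whose relative position changes as the line turns. Proposition \ref{prop:rigidity} forbids this change from carrying entropy.

\begin{proposition}\label{prop:direction}
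We have $H([e_0]_k)=o(k)$.
\end{proposition}

\begin{proof}
Take two points of $\Omega$ with law $\PP$ which share the same $\GG_0$-data and are conditionally independent given $\GG_0$. Mark the variables of the second point with a prime. Then $\ell_0'=\ell_0$. Since $h_0>0$, \eqref{eq:birkhoff} shows that the two futures differ almost surely, and so $x_0\ne x_0'$. By \eqref{eq:tube} and conditional independence,
\begin{equation}\label{eq:joint}
  I(W_n,W_n';\GG_0\mid[\ell_0]_{\chi n})\le2H(W_n\mid[\ell_0]_{\chi n})-2nh_0=o(n).
\end{equation}

Let $m=\lfloor cn\rfloor$, let $\CC$ be generated by $[\ell_0]_{\chi n}$, $W_n$, and $W_n'$, and let $\BB=\FF_n\vee\CC$. Put
\[
  z=\fii_{W_n}(0)-\fii_{W_n'}(0),\qquad a=\la e_0,z\ra/r_n,\qquad U=a+y_n.
\]
Then $a$ is $\BB$-measurable, and \eqref{eq:basic} applied to both points gives $U=r_n'y_n'/r_n$.

We check the assumptions of Proposition \ref{prop:rigidity}. As $y_n$ is measurable with respect to $\GG_0\vee W_n$,
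\[
  I([y_n]_m;\BB\mid\FF_n)\le H([y_0]_{\chi n}\mid\FF_n)+H(W_n'\mid[\ell_0]_{\chi n})-H(W_n'\mid\GG_0,W_n).
\]
The first term is $o(n)$ by \eqref{eq:basic} and (E1). The last entropy equals $nh_0$, so \eqref{eq:tube} proves (1). By \eqref{eq:precision}, $H([e_n]_m\mid\CC)=o(n)$, and hence \eqref{eq:beta} gives $H([y_n]_m\mid\CC)\le\beta m+o(n)$. The same holds for $y_n'$. Furthermore, w.h.p.\ the ratio $r_n'/r_n$ is $2^{o(n)}$ and is determined by $\CC$ up to an error $2^{-cn+o(n)}$. Thus $H([U]_m\mid\CC)\le\beta m+o(n)$, which proves (2).

The two conclusions of the proposition give
\[
  H([a]_m\mid\CC)\le H([a]_m\mid\CC,[y_n]_m)+I([y_n]_m;\BB\mid\CC)=o(n).
\]
W.h.p.\ $|a|\le2^{o(n)}$, so by \eqref{eq:precision}, $\CC$ and $[a]_m$ determine $\la e_0,z\ra=r_na$ up to an error $2^{-\chi n-m+o(n)}$. The vector $z$ is $\CC$-measurable and lies within $2\cdot2^{-cn}$ of $x_0-x_0'$, which is non-zero and orthogonal to $e_0$. So w.h.p.\ the function $e\mapsto\la e,z\ra$ has derivative of modulus at least $1/n$ on an arc containing $S^1\cap[e_0]_{\chi n}$. Therefore $\CC$ and $[a]_m$ determine $e_0$ up to an error $2^{-\chi n-m+o(n)}$, and (E1) yields
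\[
  H([e_0]_{\chi n+m}\mid[\ell_0]_{\chi n},W_n,W_n')=o(n).
\]
By \eqref{eq:joint} we may drop $W_n$ and $W_n'$ from the conditioning. We may then drop $[y_0]_{\chi n}$ as well, since $I([y_0]_{\chi n};\FF_0\mid[e_0]_{\chi n})=o(n)$ by \eqref{eq:beta}. Hence $f(k)=H([e_0]_k)$ satisfies $f((1+c/\chi)k)-f(k)=o(k)$. Summing along a geometric sequence gives $f(k)=o(k)$.
\end{proof}

Together with \eqref{eq:beta}, the proposition shows that
\begin{equation}\label{eq:unconditional}
  H([y_0]_k)=\beta k+o(k)\qquad\text{and}\qquad I([y_0]_k;\FF_0)=o(k).
\end{equation}
This approximate independence is available at arbitrarily fine scales. It replaces the convolution structure of a self-similar measure.

\begin{proposition}\label{prop:concentration}
For every $C>0$ we have $H([\ell_n]_{Cn}\mid\ell_0)=o(n)$. If $\beta>0$, then also $H([a_n]_{Cn}\mid\ell_0)=o(n)$.
\end{proposition}

\begin{proof}
Let $m=\lfloor Cn\rfloor$. Let $\bar r$ be the least integer power of $2^{1/n}$ which is at least $r_n$; it takes $O(n^2)$ values. Let $\CC$ be generated by $[y_0]_{\chi n}$ and $\bar r$, put $\BB=\FF_n\vee\CC$, and consider
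\[
  U=\frac{y_0}{\bar r}=\frac{a_n}{\bar r}+\frac{r_n}{\bar r}\,y_n.
\]
Since $\bar r=2^{-\chi n+o(n)}$ w.h.p., each of $[U]_m$ and $[y_0]_{\chi n+m}$ has entropy $o(n)$ given the other and $\bar r$. Assumption (1) of Proposition \ref{prop:rigidity} holds because $H([y_0]_{\chi n}\mid\FF_n)=o(n)$, and (2) follows from \eqref{eq:unconditional}. We conclude that
\begin{equation}\label{eq:determined}
  H([y_0]_{\chi n+m}\mid[y_0]_{\chi n},[y_n]_m)=o(n).
\end{equation}
By \eqref{eq:unconditional}, it follows that
\[
  H([y_n]_m\mid[y_0]_{\chi n+m})\le H([y_0]_{\chi n})+H([y_n]_m)-H([y_0]_{\chi n+m})+o(n)=o(n).
\]
As $H([e_n]_m)=o(n)$ by Proposition \ref{prop:direction}, the first assertion is proved.

Suppose that $\beta>0$. Take a second point which shares the $\FF_n$-data and is conditionally independent given $\FF_n$. Mark its variables with a tilde, so that $\tilde y_0=a_n+r_n\tilde y_n$. By Lemma \ref{lem:LY}, the law of $y_n$ given $\FF_n$ is almost surely non-atomic. The law of $y_n-\tilde y_n$ does not depend on $n$, so $|y_n-\tilde y_n|\ge1/n$ w.h.p. Solving two linear equations, we see that the level $m$ cells of $y_0,\tilde y_0,y_n,\tilde y_n$ determine $a_n$ up to an error $O(n2^{-m})$ w.h.p.

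Each of $[y_0]_{\chi n}$, $[\tilde y_0]_{\chi n}$, and $[a_n]_{\chi n}$ has entropy $o(n)$ given any other. So \eqref{eq:determined}, applied to both points, gives
\[
  H([a_n]_m\mid[a_n]_{\chi n},[y_n]_m,[\tilde y_n]_m)=o(n).
\]
By conditional independence and \eqref{eq:unconditional}, $I([y_n]_m,[\tilde y_n]_m;\FF_n)=o(n)$. Since $a_n$ is $\FF_n$-measurable, we get $H([a_n]_m\mid[a_n]_{\chi n})=o(n)$. Hence $H([a_n]_m\mid[y_0]_{\chi n})=o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $s=\dimaff(X)$. By Proposition \ref{prop:variational}, both maxima equal $\Delta=\Delta(\VV)$, and $\Delta\ge\max\{s-1,\kappa(\VV)\}$. It remains to show that $\kappa(\VV)\ge\Delta$ if $\Delta>\max\{0,s-1\}$. In this case the measure of Proposition \ref{prop:variational} has $h_0=\Delta\chi'>0$ and $\beta<1$. Fix $C>0$ and $0\le t<\Delta$. Given $\GG_0$ and $[\ell_n]_{2Cn}$, with $n$ large, the possible values of $W_n$ all occur in one of the sums defining $Z_n(t,2^{-Cn})$. By (E3) and Proposition \ref{prop:concentration},
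\[
  \log Z_n(t,2^{-Cn})\ge H(W_n\mid\GG_0,[\ell_n]_{2Cn})+t\,\EE\log\lambda_n=(\Delta-t)\chi'n-o(n).
\]
This is positive for large $n$, so $\kappa(\VV)\ge t$.

For the Assouad dimension we use the embedding of weak tangents from \cite{BKR} and \cite[Lemma 4.5]{BKY}. Take $\VV=\RP$, and let $F=\lim_n\rho_n^{-1}(X-x_n)\cap B$ be a weak tangent with $\dimh(F)=\dima(X)$. Let $\iii_n$ be the longest word with $x_n\in\fii_{\iii_n}(X)$ and $\delta\alpha_2(A_{\iii_n})>\rho_n$. Then $X\cap B(x_n,\rho_n)\subset\fii_{\iii_n}(X)$ and $\amin\delta\le\|\rho_nA_{\iii_n}^{-1}\|\le\delta$. The maps $z\mapsto\fii_{\iii_n}^{-1}(x_n+\rho_nz)$ therefore accumulate at a non-constant affine map $G$ with $G(F)\subset X$. If $G$ is invertible, then $\dimh(F)\le s$. Otherwise $G(F)$ lies in a slice, and $\dimh(F)\le1+\dimh(G(F))\le1+\Delta$. In both cases $\dima(X)\le\max\{s,1+\kappa\}$.

The last assertion follows from Theorem \ref{thm:BKY}(1) and the case $\VV=X_F$.
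\end{proof}

\section{Explicit systems}\label{sec:explicit}

In this section we prove Theorem \ref{thm:explicit}. The algebraic cases rest on a standard Liouville-type estimate.

\begin{lemma}\label{lem:liouville}
Let $Y\subset\R^k$ be a compact semialgebraic set defined over $\mathbb Q$, and let $\mathbb K$ be a real number field. There is $C_1$ with the following property. Let $F\ge0$ be a polynomial of degree at most four and $R$ a closed box meeting $Y$. Suppose that the coefficients of $F$ and the coordinates of the corners of $R$ lie in $\mathbb K$, and have a common denominator and all conjugates bounded by $M\ge2$. Then $\min_{Y\cap R}F$ is zero or at least $M^{-C_1}$.
\end{lemma}

\begin{proof}
Let $u$ be the vector of coefficients and corner coordinates. By the Tarski--Seidenberg theorem, the minimum is a semialgebraic function of $u$ defined over $\mathbb Q$. So there are finitely many integer polynomials $p_j(u,z)$ such that, for every $u$, the minimum is a root of some $p_j(u,\cdot)\not\equiv0$. The coefficients of $p_j(u,\cdot)$ have denominators and conjugates bounded by $M^{O(1)}$. Taking field norms shows that the non-zero ones have modulus at least $M^{-O(1)}$. The non-zero roots then obey a bound of the same form.
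\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Fix $\ell=(e,y)$ and $\ell'=(e',y')$ in $\LL$, with directions $V$ and $V'$. Let $S$ be the set of words in the corresponding sum for $Z_n(t,2^{-Cn})$. The constant $C$ will be large in terms of the system, and $n$ will be large.

\emph{Algebraic parameters.} For $\xi,\xi'\in\R^3$, let $F(\xi,\xi')=\sum_{\iii\in S}|G_\iii\xi\times\xi'|^2$, where $G_\iii$ is the linear map $(e,y)\mapsto(A_\iii^\top e,\,y-\la e,\fii_\iii(0)\ra)$. By \eqref{eq:action}, $F(\ell,\ell')\le4N^n2^{-2Cn}$. Let $R$ be a closed dyadic cube of side $2^{-C_0n}$ containing $(\ell,\ell')$, where the integer $C_0$ is large in terms of $\amin$. Lemma \ref{lem:liouville} applies to $Y=\LL^2$ with $M=2^{O(n)}$, uniformly in $S$ and $C$. If $C$ is large, then $F$ vanishes at some $(\tilde\ell,\tilde\ell')\in\LL^2\cap R$. Thus $\fii_\iii^{-1}\tilde\ell=\pm\tilde\ell'$ for all $\iii\in S$. Because $R$ is small, the sign is positive, and passing from $\ell$ to $\tilde\ell$ changes $\lambda_\iii$ by a factor at most $2$. Hence $Z_n(t,0)\ge2^{-t}Z_n(t,2^{-Cn})$. Since $Z_n(t',0)\ge2^{c(t-t')n}Z_n(t,0)$ for $t'<t$, we get $\kappa_0\ge\kappa$. The reverse inequality is trivial.

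In the remaining two cases we show that $\#S=O(n)$. Then $Z_n(t,2^{-Cn})=O(n2^{-ctn})$, and so $\kappa=0$.

\emph{Separated cones.} Let $\QQ\subset\RP$ be the closed interval given by the first quadrant, and let $\QQ'=\QQ^\perp$ be the closure of its complement. The intervals $A_i\QQ\subset\QQ$ have disjoint interiors, and so do the intervals $A_i^{-1}\QQ'=(A_i^\top\QQ)^\perp\subset\QQ'$. For each $k$, the same is therefore true of the families $\{A_\jjj\QQ\}_{\jjj\in\Sigma_k}$ and $\{A_\jjj^{-1}\QQ'\}_{\jjj\in\Sigma_k}$. These intervals have length at least $\amin^k$.

If $\iii=i_1\cdots i_n\in S$ and $C$ is large, then $A_\iii V'$ is within $\amin^n$ of $V$. Let $k\le n$ be the largest index with $A_{i_{k+1}\cdots i_n}V'\in\QQ$, or $k=0$ if there is none. If $k\ge1$, then $A_\iii V'\in A_{i_1\cdots i_k}\QQ$, which leaves at most four choices for $i_1\cdots i_k$. If $k+2\le n$, then $V'\in A_{i_{k+2}\cdots i_n}^{-1}\QQ'$, which leaves at most two choices for $i_{k+2}\cdots i_n$. Hence $\#S\le8N(n+1)$.

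\emph{Free algebraic matrices.} Let $M_i$ be a scalar multiple of $A_i$ with algebraic entries. Apply Lemma \ref{lem:liouville} to $\sum_{\iii\in S}\det(M_\iii^\top\xi,\xi')^2$ on $S^1\times S^1$. Its value at $(e,e')$ is at most $2^{O(n)-2Cn}$, so it has a zero when $C$ is large. Thus there are $W,W'\in\RP$ with $A_\iii W'=W$ for all $\iii\in S$. Fix $\jjj\in S$. The elements $A_\jjj^{-1}A_\iii$, $\iii\in S$, of the free group are distinct, have word length at most $2n$, and fix $W'$. The stabilizer of $W'$ is a solvable subgroup of a free group, so it is trivial or cyclic. As the $k$th power of a non-trivial element has length at least $|k|$, we get $\#S\le4n+1$.
\end{proof}

\section{Typical systems}\label{sec:typical}

In this section we prove Theorem \ref{thm:typical}. Higher order transversality, used as in \cite{Hoc}, shows that nearly collinear triples are rare for most parameters. A large slice produces too many of them. The ergodic measure depends on the parameter, and we deal with this by comparing it with countably many fixed measures; see \cite{BSS} for a related treatment of all ergodic measures simultaneously.

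\begin{lemma}\label{lem:sublevel}
Let $K\subset\R^d$ be a closed cube, $t>d-1$, and $\mu$ a measure on $K$ with $\mu(B(\theta,\rho))\le\rho^t$ for all $\theta$ and $\rho$. For each $k\ge0$ and $b>0$ there is $\eta>0$ with the following property. If $f$ has derivatives up to order $k+1$ bounded by $1/b$ on $K$, and $|\partial^\gamma f|\ge b$ on $K$ for some $|\gamma|=k$, then $\mu(\{|f|\le\rho\})=O(\rho^\eta)$, uniformly in $f$.
\end{lemma}

\begin{proof}
Choose an integer $M\ge2$ with $M(t-d+1)\ge2$, and put $\rho_j=\rho^{(M+1)^{-j}}$. We may assume that $\rho_k<\min\{1,b\}$. If $|f(\theta)|\le\rho$, let $j\in\{1,\ldots,k\}$ be the least order at which some partial derivative of $f$ at $\theta$ exceeds $u=\rho_j$ in modulus. Then $\theta$ lies in
\[
  E=\{|g|\le u^{M+1},\ |\nabla g|>u\}
\]
for some partial derivative $g$ of order $j-1$. There are boundedly many such sets.

Cover $E$ by $O(u^{-d})$ balls centred in $E$, whose radius is a small constant times $u$. In each ball, $\nabla g$ differs from its value $w$ at the centre by at most $|w|/2$. Two points of $E$ in the ball whose projections to $w^\perp$ are within $u^M$ are therefore within $O(u^M)$ of each other. So $E$ is covered by $O(u^{-d-(M-1)(d-1)})$ balls of radius $u^M$, and $\mu(E)=O(u^{M(t-d+1)-1})=O(\rho_k)$.
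\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
Extend $\pi_\theta$ to finite words by $\pi_\theta(\iii)=\fii_\iii(0)$, and let
\[
  D_\theta(\iii_1,\iii_2,\iii_3)=\det\bigl(\pi_\theta(\iii_2)-\pi_\theta(\iii_1),\,\pi_\theta(\iii_3)-\pi_\theta(\iii_1)\bigr).
\]
The series defining $\pi_\theta$ converges geometrically in a complex neighbourhood of each parameter. Hence $D_\theta$ is analytic in $\theta$. On compact subsets of $\Theta$, each of its derivatives is uniformly bounded and depends continuously on the words in $\Sigma_*\cup\Sigma$.

A \emph{chart} consists of a closed cube $K\subset\Theta$ with rational corners and non-empty words $\uuu_1,\uuu_2,\uuu_3$ of a common length $q$, such that some fixed derivative $\partial^\gamma D_\theta(\iii_1,\iii_2,\iii_3)$ is bounded away from zero for $\theta\in K$ and all finite words $\iii_j$ beginning with $\uuu_j$. There are countably many charts. If $D_\theta$ is not identically zero for a triple of infinite words, then at every $\theta$ one of its derivatives is non-zero. So every $\theta$ lies in a chart whose words are prefixes of this triple.

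Let $p_1,p_2,\ldots$ enumerate the Markov measures on $\Sigma$ of all finite orders with positive rational initial and transition probabilities. Define a finite measure on non-empty finite words by $\mathfrak m(\iii)=|\iii|^{-2}\sum_j2^{-j}p_j([\iii])$. Given a chart, put
\[
  M_\theta(\rho)=\mathfrak m^3\bigl(\{(\iii_1,\iii_2,\iii_3):\iii_j\text{ begins with }\uuu_j\text{ and }|D_\theta(\iii_1,\iii_2,\iii_3)|\le\rho\}\bigr).
\]
For $\mu$ as in Lemma \ref{lem:sublevel}, Fubini's theorem gives $\int M_\theta(\rho)\,d\mu(\theta)=O(\rho^\eta)$. Thus the Borel set of $\theta\in K$ satisfying
\begin{equation}\label{eq:bad}
  \sum_{k\ge1}2^{\eps k}M_\theta(2^{-k})=\infty\quad\text{for all }\eps>0
\end{equation}
is $\mu$-null. By Frostman's lemma it has Hausdorff dimension at most $d-1$. We show that every exceptional parameter satisfies \eqref{eq:bad} in some chart.

Fix an exceptional $\theta$. The normalization $\fii_i(B)\subset B$ changes $D_\theta$ only by a constant factor. Proposition \ref{prop:variational} gives an ergodic $\PP$ with $h_0>0$ and $\beta<1$. Let $\nu$ be the conditional law of $\omega_1\omega_2\cdots$ given $\GG_0$. It is almost surely non-atomic, so its support is uncountable. By non-degeneracy and countability, there are a chart with $\theta\in K$ and $b>0$ such that the event
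\[
  G=\{\nu([\uuu_j])\ge b\text{ for }j=1,2,3\}
\]
has positive probability.

\emph{The case $\beta>0$.} Fix $C>0$ and let $Z=[a_n]_{Cn}$. By the chain rule and Proposition \ref{prop:concentration},
\[
  \sum_{k=0}^{n-q}I(\omega_{k+1}\cdots\omega_{k+q};Z\mid\GG_k)\le qH(Z\mid\GG_0)=o(n).
\]
Choose $k=k(n)$ for which the summand tends to zero. By Pinsker's inequality and $\PP(T^{-k}G)=\PP(G)$, for large $n$ there is an event of positive probability on which each of $\uuu_1,\uuu_2,\uuu_3$ has positive conditional probability, given $\GG_k$ and $Z$, of being $\omega_{k+1}\cdots\omega_{k+q}$. This conditioning fixes $e_0$, $Z$, and $W_k=\www$. Hence there are $\iii_j\in\Sigma_{n-k}$ beginning with $\uuu_j$ such that the three points $\fii_{\www\iii_j}(0)$ lie in a strip of width $O(2^{-Cn})$. Dividing by $\det A_\www$, we get
\[
  |D_\theta(\iii_1,\iii_2,\iii_3)|=O(\amin^{-2n}2^{-Cn}).
\]
The uniform Bernoulli measure is one of the $p_j$, so this triple has $\mathfrak m^3$-mass at least a constant times $n^{-6}N^{-3n}$. As $C$ is arbitrary, \eqref{eq:bad} follows.

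\emph{The case $\beta=0$.} By Proposition \ref{prop:direction} and \eqref{eq:unconditional}, $H([\ell_0]_{\chi n})=o(n)$. So \eqref{eq:tube} gives $H(W_n)=nh_0+o(n)$, that is, the process $(\omega_n)$ has entropy $h_0$. Fix $\eps>0$. Approximating its transition probabilities of high order and applying Birkhoff's theorem, we find a measure $p$ in our list such that, almost surely for all large $n$,
\[
  p([W_n])\ge2^{-(h_0+\eps)n}\qquad\text{and}\qquad\nu([W_n])\le2^{-(h_0-\eps)n}.
\]
Fix a realization of $\nu$ in $G$ for which these bounds hold $\nu$-almost surely for large $n$, and which is carried by codings of points of $\ell_0$. For each $j$ and large $n$, the words $\iii\in\Sigma_n$ which begin with $\uuu_j$ and have $\nu([\iii])>0$ then have total $p$-measure at least $\frac b22^{-2\eps n}$. For each such word, $\fii_\iii(0)$ is within $2^{-cn}$ of $\ell_0$. Therefore $M_\theta(O(2^{-cn}))$ is at least a constant times $n^{-6}2^{-6\eps n}$. As $\eps$ is arbitrary, \eqref{eq:bad} follows. This proves the dimension bound.

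To prove meagreness, note that $\Delta<t$ if and only if $Z_n(t)<1$ for some $n$. Each $Z_n(t)$ is upper semicontinuous in $\theta$, being the maximum over the compact set $\LL$ of a jointly upper semicontinuous function. So $\Delta$ is upper semicontinuous, whereas $\dimaff(X_\theta)$ is continuous. The exceptional set is thus a countable union of relatively closed sets of admissible parameters. By the dimension bound they have empty interior.

It remains to check the two families. Removing a common prefix $\www$ from three words divides $D_\theta$ by $\det A_\www$, so we may always remove it.

(1) After relabelling, three distinct words without a common prefix can be written as $\iii,\jjj,\kkk$, where $i_1\ne j_1$, and where the longest common prefix $\www$ of $\iii$ and $\kkk$ is non-empty unless $i_1,j_1,k_1$ are distinct. Take distinct translations with no three collinear, and let all matrices equal $uR$, with $R$ a rotation. As $u\downarrow0$,
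\[
  \pi(\iii)-\pi(\jjj)\to v_{i_1}-v_{j_1},\qquad u^{-|\www|}(\pi(\iii)-\pi(\kkk))\to R^{|\www|}(v_i-v_k)
\]
for some letters $i\ne k$. For a suitable $R$ these limits are not parallel.

(2) For $i_1\ne j_1$, the linear map $L_{\iii\jjj}\colon\mathsf v\mapsto\pi_{\mathsf v}(\iii)-\pi_{\mathsf v}(\jjj)$ has the form $v_{i_1}-v_{j_1}+\sum_lE_lv_l$, where $\sum_l\|E_l\|\le2\alpha/(1-\alpha)$ and $\alpha=\max_i\|A_i\|<\frac12$. As in \cite{Sol}, one of $E_{i_1},E_{j_1}$ has norm at most $\alpha/(1-\alpha)<1$. So $L_{\iii\jjj}$ maps the unit ball onto an ellipse lying between two fixed discs centred at the origin.

In an uncountable set of words, choose a non-isolated word $\iii$, another word $\jjj$, and a third word $\kkk$ close to $\iii$. After removing the common prefix, we have $i_1\ne j_1$, $\iii=\www\iii'$, and $\kkk=\www\kkk'$, with $i_1'\ne k_1'$ and $|\www|$ as large as we wish. If the three points were collinear for all $\mathsf v$, then the rank two maps $L_{\iii\jjj}$ and $A_\www L_{\iii'\kkk'}$ would have parallel values everywhere, and hence be proportional. This would bound $\alpha_1(A_\www)/\alpha_2(A_\www)$ by a constant, which contradicts domination when $|\www|$ is large.
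\end{proof}

\end{document}
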